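\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{asm}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\QNF}{\mathrm{QNF}}

\begin{document}

\title{Complex distortion method for the flat limit of Kerr--de~Sitter quasinormal modes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limit of the quasinormal spectrum of a subextremal Kerr--de~Sitter black hole as the cosmological constant $\Lambda$ tends to zero. Away from the negative imaginary axis, the frequencies converge with multiplicities to those of the Kerr black hole. The remaining frequencies condense onto the whole of this axis and obey a Weyl law of order $\Lambda^{-3/2}$. The results hold for the wave equation and for the Teukolsky equations of every spin, for all angular modes at once. Convergence was previously known for the conformally coupled scalar field in a sector. The proof adapts the distortion and gluing argument used by Kameoka for Stark resonances.
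\end{abstract}

\section{Introduction}
In this paper, we find the limit of the quasinormal spectrum of Kerr--de~Sitter black holes as the cosmological constant $\Lambda=3\ve^2$ tends to zero. We study the separated wave equations
\begin{equation}\label{radial}
(\Delta\partial_r)^2u=\bigl(-k^2+(\lambda-4is\Xi\omega r+\mu\ve^2r^2)\Delta\bigr)u
\end{equation}
and $L_{\ve,m}(\omega)S=\lambda S$. Here $\omega\in\CC$ is the frequency, $m\in s+\ZZ$ is the azimuthal number, $\Xi=1+\ve^2a^2$,
\[
\Delta=(r^2+a^2)(1-\ve^2r^2)-2Mr,\qquad k=\Xi\bigl(\omega(r^2+a^2)-am\bigr)-\tfrac{is}{2}\Delta',
\]
and, with $E(y)=(1-y^2)(1+\ve^2a^2y^2)$,
\[
L_{\ve,m}(\omega)=-\partial_yE\partial_y+\frac{\bigl(\Xi(a\omega(1-y^2)-m)+\frac s2E'\bigr)^2}{E}+4s\Xi a\omega y+\mu\ve^2a^2y^2 .
\]
This operator acts on $L^2(-1,1)$ with the Friedrichs boundary conditions and has compact resolvent (see the appendix).

\begin{asm}\label{asm}
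The parameters $M>0$, $a\in(-M,M)$, $s\in\frac12\ZZ$ and $\mu\in\RR$ are fixed, and $\ve\ge0$ is small.
\end{asm}

For $s=0$ the system comes from $\Box_g\phi=\mu\ve^2\phi$. Thus $\mu=0$ gives the wave equation and $\mu=2$ gives the conformally coupled equation. For $\mu=2+4s^2$ it is the Teukolsky equation of spin $s$, with radial function $\Delta^{-s/2}u$ and a constant shift of $\lambda$ (see~\cite{STU}).

We begin with the definition of quasinormal frequencies. Let $r_\pm$ be the zeros of $\Delta$ near $M\pm\sqrt{M^2-a^2}$. For $\ve>0$, let $r_c\sim1/\ve$ be its largest zero. Put
\[
\nu_+=-2ik(r_+)/\Delta'(r_+),\qquad \nu_c=2ik(r_c)/\Delta'(r_c).
\]
A solution of \eqref{radial} on $(r_+,r_c)$ is \emph{outgoing} at $r_\bullet$, $\bullet\in\{+,c\}$, if it equals $|r-r_\bullet|^{\nu_\bullet/2}f(r)$ with $f$ holomorphic near $r_\bullet$. Let $u_\bullet$ be the Frobenius solution with $f(r_\bullet)=1/\Gamma(1+\nu_\bullet)$. With this normalization it extends to an entire function of $(\omega,\lambda)$, and $u_+$ is continuous in $\ve\ge0$. By the Frobenius recursion, $u_\bullet$ spans the outgoing solutions unless it vanishes identically. In that case $\nu_\bullet$ is a negative integer and every solution is outgoing at $r_\bullet$.

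For $\ve=0$ we have $r_c=\infty$, which is an irregular singular point. We then take $\omega$ outside the cut
\[
\Sigma=-i[0,\infty).
\]
There is a unique solution $u_c$ with
\begin{equation}\label{jost}
u_c=e^{i\omega r}r^{2iM\omega-s-1}\bigl(1+\OO(r^{-1})\bigr),\qquad r\to\infty,\quad|\arg r|\le\pi/2,
\end{equation}
and it is holomorphic in $(\omega,\lambda)\in(\CC\setminus\Sigma)\times\CC$ (see~\cite[Chapter~7]{O}).

In both cases we set $W_{\ve,m}(\omega,\lambda)=\Delta(u_+\partial_ru_c-u_c\partial_ru_+)$. This Wronskian vanishes exactly when some nonzero solution is outgoing at both ends. We call $\omega$ a \emph{quasinormal frequency}, and write $\omega\in\QNF_\ve$, if $W_{\ve,m}(\omega,\lambda)=0$ for some $m$ and some eigenvalue $\lambda$ of $L_{\ve,m}(\omega)$. No mode is lost by separating variables (Remark~\ref{separation}).

If $U$ is a disc whose boundary avoids the spectrum of $L_{\ve,m}(\omega_0)$, then
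\begin{equation}\label{det}
F_{\ve,m,U}(\omega)=\prod_{\lambda\in U\cap\operatorname{Spec}L_{\ve,m}(\omega)}W_{\ve,m}(\omega,\lambda),
\end{equation}
with eigenvalues repeated according to algebraic multiplicity, is holomorphic near $\omega_0$. Indeed, it is the determinant of $W_{\ve,m}(\omega,L_{\ve,m}(\omega))$ on the range of a Riesz projection. We define the multiplicity of $\omega_0$ by
\[
n_\ve(\omega_0)=\sum_m\sup_U\operatorname{ord}_{\omega_0}F_{\ve,m,U}.
\]
A simple eigenvalue $\lambda(\omega)$ thus contributes the order of vanishing of $W_{\ve,m}(\omega,\lambda(\omega))$.

\begin{thm}\label{thm-0}
Under Assumption~\ref{asm}, the Kerr spectrum $\QNF_0$ is discrete in $\CC\setminus\Sigma$ and its multiplicities are finite.
\end{thm}

For the scalar field, discreteness is due to Stucker~\cite{St} and, in a sector, to Gajic and Warnick~\cite{GW}. We need it for all $s$ and give a short proof in the appendix.

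We now turn to the limit $\ve\to0+$. Our two main results are the following.

\begin{thm}\label{thm-1}
Under Assumption~\ref{asm}, $\QNF_\ve$ converges to $\QNF_0$ in $\CC\setminus\Sigma$ with multiplicities. That is, for each $\omega_0\in\CC\setminus\Sigma$ and each sufficiently small $\gamma>0$, there is $\ve_0>0$ such that
\[
\sum_{|\omega-\omega_0|\le\gamma}n_\ve(\omega)=n_0(\omega_0),\qquad 0<\ve<\ve_0.
\]
\end{thm}

\begin{thm}\label{thm-2}
Under Assumption~\ref{asm}, every $\varphi\in C_c(\CC)$ satisfies
\[
\lim_{\ve\to0+}\ve^3\sum_{\omega\in\QNF_\ve}n_\ve(\omega)\varphi(\omega)=\int_0^\infty\varphi(-it)\,t^2\,dt .
\]
In particular, for fixed $R>0$ the number of quasinormal frequencies with $|\omega|\le R$ is $(\sqrt3+o(1))R^3\Lambda^{-3/2}$ as $\Lambda\to0+$.
\end{thm}

The set of limit points of $\QNF_\ve$ in $\CC$ is therefore exactly $\QNF_0\cup\Sigma$, and the region in Theorem~\ref{thm-1} cannot be enlarged. Proposition~\ref{density} gives the contribution of the individual angular modes to Theorem~\ref{thm-2}.

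\begin{example}
The choice $s=\pm2$, $\mu=18$ describes gravitational perturbations. For $a=0$, the numerical values of the first quadrupole frequencies are $M\omega\approx0.374-0.089i$, $0.347-0.274i$, $0.301-0.478i$. The fundamental spherically symmetric scalar frequency is $M\omega\approx0.110-0.105i$ (see~\cite{BCS}). Theorem~\ref{thm-1} applies to all four, while only the first lies in the sector $|\arg(-i\omega)|<2\pi/3$.
\end{example}

The mathematical study of quasinormal modes goes back to \cite{BM}, \cite{SZ}. For Kerr--de~Sitter black holes see \cite{D}, \cite{V}. The closest earlier result is \cite[Theorem~1.2]{GW}. There Gevrey estimates are used to prove convergence as $\Lambda\to0+$ for $s=0$, $\mu=2$ in the sector $|\arg(-i\omega)|<2\pi/3$. The same paper points out that complex scaling reaches all of $\CC\setminus\Sigma$ when $\Lambda=0$, but does not directly give an analysis uniform in $\Lambda$. Hintz and Xie~\cite{HX} and Hintz~\cite{Hi} showed that scalar frequencies with $\im\omega\ge-C\sqrt\Lambda$ approach those of de~Sitter space after rescaling. Theorem~\ref{thm-2} concerns the much larger family of frequencies of size one. The accumulation onto the cut has been studied numerically in \cite{ZP}.

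Our method comes from Kameoka's proof~\cite{K} that Stark resonances are limits of eigenvalues of $P-i\ve x^2$, which builds on Zworski~\cite{Z}. In \cite{K} a complex distortion is chosen to give the operator a sign, and the sign yields an estimate near infinity which is uniform in $\ve$. The operator with $\ve=0$ is used only on a large compact set, and the two pieces are glued. The unbounded perturbation thus never has to be small. We treat the term $\ve^2r^2$ in $\Delta$ in the same way. Our distorted contour spirals into the cosmological horizon and becomes the usual complex scaling at $\ve=0$. The main additional difficulty is uniformity in $\lambda$ and $m$, for which the contour has to depend on them.

The rest of the paper is arranged in four parts. Section~2 introduces the distortion and the sign condition. Section~3 gives uniform estimates for outgoing solutions and derives Theorems~\ref{thm-1} and~\ref{thm-2}. Two technical lemmas used there are proved in Section~4. The appendix treats the angular operator and Theorem~\ref{thm-0}.

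\section{Complex distortion near the cosmological horizon}
At either end, \eqref{radial} can be written as
\begin{equation}\label{normal}
(D\partial_x)^2v=Qv,\qquad Q=\sigma^2+(\lambda+w)D,\qquad D=x(x+\delta)p(x).
\end{equation}
For $\delta>0$ the outgoing exponent at $x=0$ is $\nu/2$, where $\nu=2\sigma(0)/D'(0)$.

At the event horizon we take $x=r-r_+$, $v=u$, $D=\Delta$, $\sigma=-ik$ and $w=-4is\Xi\omega r+\mu\ve^2r^2$. Then $\delta=r_+-r_-\to2\sqrt{M^2-a^2}$ and $p\to1$ locally uniformly as $\ve\to0$.

At the far end we take $\rho=1/r$, $x=\rho-1/r_c$, $v=ru$ and $D=\rho^4\Delta$. We have
\[
\partial_r\Delta\partial_ru=\rho\bigl((Dv')'+\rho(\rho^{-2}D)'v\bigr),\qquad \rho^2\partial_r\Delta=-D'+4D/\rho .
\]
These identities give \eqref{normal} with
\begin{align*}
D&=(1+a^2\rho^2)(\rho^2-\ve^2)-2M\rho^3,\\
\sigma&=-i\Xi\bigl(\omega+a(a\omega-m)\rho^2\bigr)+\tfrac s2D',\\
w&=(\mu-2-4s^2)\ve^2\rho^{-2}+(2+4s^2)(M\rho-a^2\rho^2)+4is\Xi a(a\omega-m)\rho .
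\end{align*}
The small zeros of $D$ are $\rho=\pm\ve+\OO(\ve^2)$. Hence
\[
\delta=2\ve+\OO(\ve^2),\qquad \rho=x+\delta/2+\OO(\ve^2),\qquad p=1+\OO(|x|+\ve).
\]
Near $x=0$ the only possible singular points are $0$, $-\delta$ and the point $\rho=0$, which is close to $-\delta/2$. They merge as $\ve\to0$. Suppose that $\omega$ is bounded, $|x|$ and $\ve$ are small, and $|x+\delta/2|\ge c\delta$. Then $|x|+\ve\lesssim|\rho|$ and
\begin{equation}\label{coeff}
\begin{gathered}
\sigma=-i\omega+\OO(|\rho|+|m||\rho|^2),\qquad |\sigma'|+|w|+|\rho w'|\lesssim1+|m\rho|,\\
|D|\lesssim|x\rho|,\qquad |D'|\lesssim|\rho| .
\end{gathered}
\end{equation}

Unless stated otherwise, the notation refers to the far end. We put $v_\bullet=ru_\bullet$ and $\psi_\bullet=Dv_\bullet'/v_\bullet$. Then
\begin{equation}\label{change}
\psi_\bullet=-\rho^2\frac{\Delta\partial_ru_\bullet}{u_\bullet}-\frac D\rho,\qquad W_{\ve,m}=v_+v_c(\psi_+-\psi_c).
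\end{equation}

We now state the sign condition. It is a quantitative version of the notion of a progressive path \cite[Chapter~6]{O}. Let $0<\eta\le c\le1$. Consider an oriented piecewise $C^1$ path on which $D$ and $Q$ are holomorphic and nonzero, together with a continuous branch $q$ of $Q^{1/2}$. We call the path \emph{$(c,\eta)$-dissipative} if along it
\[
\re\frac{q\,dx}{D}\ge c\Bigl|\frac{q\,dx}{D}\Bigr|,\qquad |DQ'|\le\eta|Q|^{3/2}.
\]
Let $\tau=\int|q\,dx/D|$ be measured from the initial point. To a nonzero solution of $(D\partial_x)^2v=Qv$, continued along the path, we attach
\[
\Theta=\frac{Dv'-qv}{Dv'+qv}\in\CC\cup\{\infty\}.
\]
If $|\Theta|<1$, then $v\ne0$ and $Dv'/v=q(1+\Theta)/(1-\Theta)$.

\begin{lemma}\label{sign}
On a $(c,\eta)$-dissipative path, suppose that the initial value $\Theta_{\rm in}$ satisfies $|\Theta_{\rm in}|\le1$. Then along the path
\[
|\Theta|\le1,\qquad |\Theta|\le e^{-2c\tau}|\Theta_{\rm in}|+\frac{\eta}{4c}.
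\]
Two such solutions satisfy $|\Theta_1-\Theta_2|\le2e^{-c\tau}$. If the path is open at its initial end and $\Theta\to0$ there, then $|\Theta|\le\eta/(4c)$ everywhere on it.
\end{lemma}
\begin{proof}
The Riccati equation for $Dv'/v$ gives
\[
d\Theta=-\Bigl(2\Theta+\frac{DQ'}{4q^3}(1-\Theta^2)\Bigr)\frac{q\,dx}{D}.
\]
As long as $|\Theta|\le1$, we obtain $d|\Theta|/d\tau\le-2c|\Theta|+\eta/2$. The right side is negative at $|\Theta|=1$, and the first two bounds follow. Subtracting the equations for two solutions gives $d|\Theta_1-\Theta_2|/d\tau\le(-2c+\eta/2)|\Theta_1-\Theta_2|$. For the last statement, move the initial point towards the open end.
\end{proof}

The distortion is a rotation of the variable $\zeta$ defined by
\[
x=X_\delta(\zeta)=\frac{\delta}{e^{\delta\zeta}-1}\quad(\delta>0),\qquad X_0(\zeta)=\frac1\zeta .
\]
For $0<\theta<\pi/2$ and $R>0$, let $\mathcal S_R=\{\zeta\mid|\arg\zeta|\le\theta,\ \re\zeta\ge R\}$.

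\begin{lemma}\label{distortion}
There is $c_\theta>0$ such that for all $\delta\ge0$, $\zeta\in\mathcal S_R$ and $x=X_\delta(\zeta)$,
\[
\frac{dx}{x(x+\delta)}=-d\zeta,\qquad |x|\le\frac1R,\qquad |x+\delta/2|\ge c_\theta\delta .
\]
\end{lemma}
\begin{proof}
The first identity follows by differentiation, and the second from $|e^{\delta\zeta}-1|\ge\delta\re\zeta$. For the third, $x+\delta/2=\frac\delta2\coth(\delta\zeta/2)$. In the sector $|\arg\zeta|\le\theta$, the function $\coth$ has no zeros, tends to $\infty$ at $0$ and tends to $1$ at infinity.
\end{proof}

For large $R$ and small $\ve$, the equation in $\zeta$ is therefore regular on the convex set $\mathcal S_R$, and $v_c$ continues to $\mathcal S_R$ from the real axis. If $\sigma(0)\notin(-\infty,0]$, then $v_c\not\equiv0$ and
\begin{equation}\label{start}
\psi_c(X_\delta(\zeta))\to\sigma(0)\qquad\text{as }\zeta\to\infty\text{ in }\mathcal S_R .
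\end{equation}
For $\delta>0$ this follows from the Frobenius series, because $\nu$ is not a negative integer. The same argument applies at the event horizon. For $\delta=0$ it follows from \eqref{jost} and the Cauchy estimates.

\section{The limit of vanishing cosmological constant}

\subsection{Uniform estimates for outgoing solutions}
We first treat bounded $\lambda$ by the gluing argument.

\begin{prop}\label{low}
Fix $m$, a bounded set $U\subset\CC$ and $\omega_0\notin\Sigma$. There is a disc $B$ centered at $\omega_0$ such that the following holds for every large $R$. If $\ve\ge0$ is small, then $v_c(X_\delta(R))\ne0$ on $B\times U$, and
\[
\widetilde W_{\ve,m}:=W_{\ve,m}/v_c(X_\delta(R))\to\widetilde W_{0,m}\qquad(\ve\to0+)
\]
uniformly on $B\times U$.
\end{prop}
\begin{proof}
Put $\phi=\arg(-i\omega_0)\in(-\pi,\pi)$ and $c=\frac12\cos(\phi/2)$. Consider the contour
\[
x=X_\delta(R+te^{-i\phi/2}),\qquad t\text{ decreasing from }\infty\text{ to }0 .
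\]
By Lemma~\ref{distortion} and \eqref{coeff}, on this contour
\[
Q=-\omega^2+\OO(R^{-1}+\ve),\qquad p=1+\OO(R^{-1}+\ve),\qquad DQ'=\OO(R^{-1}).
\]
Take the branch $q$ near $-i\omega$. The argument of $q\,dx/D=(q/p)e^{-i\phi/2}|dt|$ is close to $\phi/2$. So the contour is $(c,c)$-dissipative for small $B$, large $R$ and all small $\ve\ge0$. Let $\Theta_\ve(t)$ be the quotient attached to $v_c$. By \eqref{start} and Lemma~\ref{sign}, $|\Theta_\ve|\le1/4$. In particular $v_c(X_\delta(R))\neq0$.

For $T>0$, let $\Theta_\ve^T$ solve the same Riccati equation on $0\le t\le T$ with $\Theta^T_\ve(T)=0$. Lemma~\ref{sign} gives $|\Theta_\ve^T|\le1$ and
\[
|\Theta_\ve(0)-\Theta_\ve^T(0)|\le2e^{-c'T},
\]
with $c'>0$ independent of $\ve\ge0$. On the compact interval $[0,T]$, the coefficients of the Riccati equation converge uniformly as $\ve\to0$. Hence $\Theta^T_\ve(0)\to\Theta_0^T(0)$, and
\begin{equation}\label{glue}
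|\Theta_\ve(0)-\Theta_0(0)|\le4e^{-c'T}+o_T(1)
\end{equation}
uniformly on $B\times U$. Choosing $T$ first and $\ve$ afterwards, we see that $\psi_c(X_\delta(R))$ converges to its value for $\ve=0$. This proves the claim, because $\widetilde W_{\ve,m}=Dv_+'-\psi_cv_+$ at $x=X_\delta(R)$ and $u_+$ is continuous in $\ve$.
\end{proof}

\begin{remark}
Estimate \eqref{glue} corresponds to the two-term bound for the error of the approximate resolvent in \cite[Section~3.1]{K}. For a single equation, the convergence of Frobenius solutions under confluence of singular points is a classical subject (see~\cite{G}). It says nothing about frequencies whose angular momentum grows as $\ve\to0$.
\end{remark}

For large $\lambda$ we rescale. Given numbers $N_j,h_j>0$ and a sequence of equations \eqref{normal} at one of the two ends, the substitution $x=h_jz$ gives
\begin{equation}\label{scaled}
(D_j\partial_z)^2v=N_j^2Q_jv,\qquad D_j=z(z+\kappa_j)p_j(z).
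\end{equation}
Here $\kappa_j=\delta/h_j$, $p_j(z)=p(h_jz)$ and $Q_j(z)=Q(h_jz)/(N_jh_j)^2$. Let $v_j$ be the normalized outgoing solution at this end. Square roots are principal unless a branch is specified.

\begin{lemma}\label{model}
Assume that $N_j\to\infty$, $\kappa_j\to\kappa$, $\sigma(0)/(N_jh_j)\to b$, and $p_j\to1$ locally uniformly. Put $Q_\infty=b^2+z(z+\kappa)$. For each $C>0$, assume that on
\[
\{z\mid|z|\le C,\ |z+\kappa_j/2|\ge\kappa_j/C\}
\]
the function $Q_j$ is holomorphic for large $j$, with $Q_j-Q_\infty\to0$ and $Q_j'=\OO(1)$ uniformly. Suppose that $b\notin(-\infty,0]$, or that $b=0<\kappa$. Then for every sufficiently large $Z>0$, we have $v_j(Z)\ne0$ for large $j$ and
\[
\frac{D_jv_j'}{N_jv_j}(Z)\to Q_\infty(Z)^{1/2}.
\]
\end{lemma}

We postpone the proof to subsection~\ref{proof-model}.

Fix $R_0>0$. We call a sequence $(\ve_j,\omega_j,m_j,\lambda_j)$ \emph{admissible} if $0\le\ve_j\to0$, $|\omega_j|\le R_0$, $\lambda_j$ is an eigenvalue of $L_{\ve_j,m_j}(\omega_j)$, and $N_j=|\lambda_j|^{1/2}\to\infty$. By Lemma~\ref{angular}, $\arg\lambda_j\to0$ and $|m_j|\le2N_j$ for large $j$. We often drop the index $j$, and we set
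\[
h=\ve+N^{-1}.
\]

\begin{prop}\label{high}
There is $Z_0\geq1$, depending on $R_0$, such that every admissible sequence has the following properties.

\noindent
(1). For each $Z\ge Z_0$, at $x=Zh$ we have $v_+\ne0$ for large $j$ and $\psi_+/Q^{1/2}\to-1$.

\noindent
(2). If $\omega_j\to\omega\notin\Sigma$, or if $\ve_jN_j\to\infty$, then $W_{\ve_j,m_j}(\omega_j,\lambda_j)\ne0$ for large $j$.
\end{prop}
\begin{proof}
It is enough to prove the claims along a further subsequence of any given subsequence. So we assume $\omega_j\to\omega$, $m/N\to\hat m$ and $\ve N\to\beta\in[0,\infty]$.

(1). Apply Lemma~\ref{model} at the event horizon with $h_j=1$. Its hypotheses hold with $\kappa=2\sqrt{M^2-a^2}>0$ and $b=ia\hat m\in i\RR$. Hence $\Delta\partial_ru_+/(Nu_+)$ has a positive limit at $r=r_++Z_1$ for every large $Z_1$. Let $x_0$ be the far coordinate of this point. It has a positive limit, which is as small as we wish. By \eqref{change}, $\psi_+(x_0)/N$ has a negative limit.

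On $Zh\le x\le x_0$ with $Z\ge1$, we have $\rho\asymp x$, $D\asymp x^2$ and $Nx\ge Z$. Thus \eqref{coeff} gives
\[
\Bigl|\frac{Q}{N^2D}-1\Bigr|\le C(Z^{-2}+x_0^2)+o(1),\qquad |Q'|\le CN^2x,
\]
where $C$ depends only on $R_0$ and the fixed parameters. Choose $Z_0$ and $Z_1$ so that the first bound is less than $1/2$. The segment from $x_0$ down to $Zh$ is then $(1/2,C/N)$-dissipative for the branch $q=-Q^{1/2}$, and its length $\tau$ tends to infinity. At $x_0$ we have $\re(\psi_+/q)>0$, which means $|\Theta|<1$. Lemma~\ref{sign} now shows that $\Theta\to0$ at $x=Zh$.

(2). Apply Lemma~\ref{model} at the far end with $h_j=h\to0$. On the sets in that lemma we have $|\rho|\lesssim h$, and \eqref{coeff} gives
\[
\frac{\sigma}{Nh}=\frac{-i\omega_j}{1+\ve N}+\OO(h),\qquad \frac{\sigma'}N=\OO(h),\qquad \frac{|w|+|\rho w'|}{N^2}\to0 .
\]
So the assumptions on $Q_j$ hold with
\[
(b,\kappa)=\Bigl(\frac{-i\omega}{1+\beta},\frac{2\beta}{1+\beta}\Bigr)\quad(\beta<\infty),\qquad (b,\kappa)=(0,2)\quad(\beta=\infty).
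\]
In the first case $b\notin(-\infty,0]$, because $\omega\notin\Sigma$. For large $Z$ we obtain $v_c\ne0$ and $\psi_c/Q^{1/2}\to1$ at $x=Zh$. Part (1) and \eqref{change} complete the proof.
\end{proof}

\subsection{Proof of convergence to Kerr quasinormal frequencies}
\begin{proof}[Proof of Theorem~\ref{thm-1}]
Let $B\subset\CC\setminus\Sigma$ be a closed disc centered at $\omega_0$. There is $C_1$ such that, for all small $\ve\ge0$, all $m$ and all $\omega\in B$,
\begin{equation}\label{nohigh}
W_{\ve,m}(\omega,\lambda)\ne0\qquad\text{if }\lambda\in\operatorname{Spec}L_{\ve,m}(\omega),\ |\lambda|\ge C_1 .
\end{equation}
Otherwise there would be an admissible sequence contradicting Proposition~\ref{high}.(2). By Lemma~\ref{angular}, only a fixed finite set of $m$ has eigenvalues with $|\lambda|<C_1$.

For each such $m$, take a disc $U\supset\{|\lambda|\le C_1\}$ whose boundary avoids the spectrum of $L_{0,m}(\omega_0)$. After shrinking $B$, the boundary avoids the spectrum of $L_{\ve,m}(\omega)$ for $\omega\in B$ and small $\ve$. The eigenvalues in $U$ converge with multiplicities as $\ve\to0$, uniformly on $B$.

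Shrink $B$ again so that Proposition~\ref{low} applies, and replace $W_{\ve,m}$ by $\widetilde W_{\ve,m}$ in \eqref{det}. This changes neither the zeros nor their orders. The resulting holomorphic functions converge uniformly on $B$ to the one for $\ve=0$, which is not identically zero by Theorem~\ref{thm-0}. Hurwitz's theorem, summed over the finitely many $m$, gives the result.
\end{proof}

\subsection{Proof of the Weyl law on the cut}
Let $\Omega=\{|\omega|<R_0\}$ with $R_0>2$, and let $\ve>0$. We need a normalization of $v_c$ which is holomorphic across $\Sigma$. Let $v^0=(x/\delta)^{\nu/2}(1+\OO(x))$ be the Frobenius solution at the far end, and put
\[
\hat v=\frac{\ve^{-\nu}}{\Gamma(1+\nu)}\,v^0 .
\]
This is $v_c$ times a nowhere vanishing entire function of $\omega$. If $|m|\lesssim1/\ve$ and $\omega\in\Omega$, then $\ve\nu=-i\omega+\OO(\ve)$.

\begin{lemma}\label{upper}
Suppose that $\omega\in\Omega$, that $x_1\ge\delta/12$ is small, and that $(|m|+|\lambda|^{1/2})x_1\le C_0$. Then
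\[
|\hat v(x_1)|+|D\hat v'(x_1)|\le e^{C/\ve},
\]
where $C$ depends only on $C_0$, $R_0$ and the fixed parameters.
\end{lemma}

This is proved in subsection~\ref{proof-upper}. Fix $A>0$. The next proposition uses the low group of eigenvalues and the simple eigenvalues $\lambda_{\ell m}(\omega)$, $\ell\le A/\ve$, from Lemma~\ref{angular}.(2). Zeros are counted with their orders.

\begin{prop}\label{density}
Let $\ve_j\to0+$ and $\varphi\in C_c(\Omega)$.

\noindent
(1). Let $F_j(\omega)=W_{\ve_j,m_j}(\omega,\lambda_{\ell_jm_j}(\omega))$, where $\ell_j\to\infty$, $\ve_j\ell_j\to\beta$ and $|m_j|\le\ell_j$. Then $F_j\not\equiv0$ for large $j$ and
\[
\ve_j\sum_{F_j(\omega)=0}\varphi(\omega)\to\int_\beta^\infty\varphi(-it)\,dt .
\]
(2). Fix $m$ and a low group of $n$ eigenvalues, and let $F_j$ be the product of $W_{\ve_j,m}$ over this group. Then the same holds with the limit $n\int_0^\infty\varphi(-it)\,dt$.
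\end{prop}
\begin{proof}
We set $n=1$ in case (1) and $\beta=0$ in case (2), so that $\ve^2\lambda\to\beta^2$ in both cases. We write $\xi=-i\omega$.

\emph{Step 1: normalization.} In case (1), fix $Z>\max(Z_0,R_0)$ and put
\[
x_1=Z(\ve+\ell^{-1}),\qquad G_j=(D\hat v'-\psi_+\hat v)(x_1).
\]
Since $N/\ell\to1$, we have $x_1/h\to Z$. The last segment in the proof of Proposition~\ref{high}.(1) may therefore be stopped at $x_1$. That proof applies to every sequence $\omega_j\in\Omega$. So $v_+(x_1)\ne0$ and $\psi_+/Q^{1/2}\to-1$ at $x_1$, uniformly in $\Omega$. Moreover $|Q(x_1)|\asymp1$.

In case (2), put $x_1=X_\delta(R)$ with $R$ large. Let $G_j$ be the product of $D(\hat v'v_+-\hat vv_+')(x_1)$ over the group.

In both cases $G_j$ is holomorphic in $\Omega$ and has the same zeros as $F_j$. By Lemma~\ref{upper}, the subharmonic functions $\Phi_j=\ve\log|G_j|$ are uniformly bounded above.

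\emph{Step 2: the limit near $\omega=i$.} Let $\omega$ lie in a small disc $B$ centered at $i$. On $0<x\le x_1$ we have $|m|\rho+|\lambda|\rho^2\lesssim1$. Hence \eqref{coeff} gives
\[
Q=\xi^2+\lambda D+\OO(\rho),\qquad Q'=\OO(1/\rho),\qquad DQ'=\OO(x).
\]
In particular $Q$ is bounded and $\re Q\ge1/2$. Each real segment $(0,x]$ is $(c,Cx)$-dissipative, so Lemma~\ref{sign} and \eqref{start} yield
\begin{equation}\label{wkb}
\psi_c=Q^{1/2}+\OO(x),\qquad0<x\le x_1 .
\end{equation}

Substitute $x=\delta/(e^{2t}-1)$, and let $t_1$ correspond to $x_1$. Then $\partial_t\log v^0=-2\psi_c/(\delta p)$, and $e^{\nu t}v^0\to1$ as $t\to\infty$. Therefore
\[
\frac\delta2\log v^0(x_1)=-\frac{\delta\nu}2t_1+\int_{t_1}^\infty\Bigl(\frac{\psi_c}p-\frac{\sigma(0)}{p(0)}\Bigr)dt .
\]
By \eqref{wkb} and the bound on $Q'$, the integrand is $\OO(\min(1,x/\delta))=\OO(e^{-2t})$. Also $\lambda D\to\beta^2/\sinh^2t$ for fixed $t$. Dominated convergence gives
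\[
\ve\log v^0(x_1)\to I(\xi):=-\xi t_*+\int_{t_*}^\infty\Bigl(\bigl(\xi^2+\beta^2\sinh^{-2}t\bigr)^{1/2}-\xi\Bigr)dt,
\]
where $t_*=\lim t_1$.

If $\beta=0$, then $t_*=0$ and $I=0$. If $\beta>0$, substitute $y=\beta\coth t$, whose value at $t_*$ is $y_*=\beta+Z(1+\beta)$. We obtain
\[
I''(\xi)=\int_\beta^{y_*}\frac{\beta\,dy}{(y^2-\beta^2+\xi^2)^{3/2}}
=\frac1\xi-\frac1{\xi+\beta}-\int_{y_*}^\infty\frac{\beta\,dy}{(y^2-\beta^2+\xi^2)^{3/2}} .
\]
The last integral is holomorphic for $|\xi|<R_0$, because $y_*^2-\beta^2\ge Z^2$. In either case,
\[
I(\xi)-\xi\log\xi+(\xi+\beta)\log(\xi+\beta)
\]
extends holomorphically to $|\xi|<R_0$. Next, Stirling's formula gives
\[
\ve\log|\ve^{-\nu}/\Gamma(1+\nu)|\to\re(\xi-\xi\log\xi).
\]

In case (1), $G_j=(2+o(1))Q(x_1)^{1/2}\hat v(x_1)$ by \eqref{wkb}. In case (2), $G_j$ is the product of the numbers $-\hat v(x_1)\widetilde W_{\ve,m}$. By Proposition~\ref{low} and Theorem~\ref{thm-0}, the product of the $\widetilde W_{\ve,m}$ has a nonzero limit outside a discrete set. Consequently, almost everywhere in $B$,
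\begin{equation}\label{limit}
\Phi_j\to\Phi:=-n\re\bigl((\xi+\beta)\log(\xi+\beta)\bigr)+H,
\end{equation}
where $H$ is harmonic in $\Omega$.

\emph{Step 3: the limit in $\Omega$.} We use \cite[Theorem~4.1.9]{Ho}: a sequence of subharmonic functions on a connected open set, locally uniformly bounded above, either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$. By \eqref{limit}, no subsequence of $\Phi_j$ tends to $-\infty$.

Let $\Psi$ be the $L^1_{\rm loc}$ limit of a subsequence. The measure $(2\pi)^{-1}\nabla^2\Phi_j$ is $\ve$ times the counting measure of the zeros of $F_j$. On a compact subset of $\Omega\setminus\Sigma$, the number of zeros is bounded by Theorems~\ref{thm-0} and~\ref{thm-1}. So $\Psi$ is harmonic on the connected set $\Omega\setminus\Sigma$. It equals $\Phi$ on $B$, and hence on all of $\Omega\setminus\Sigma$. It follows that $\Phi_j\to\Phi$ in $L^1_{\rm loc}(\Omega)$.

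The function $\Phi$ is continuous, and its normal derivative jumps by $2\pi n$ across $\xi\in(-\infty,-\beta)$. Thus $(2\pi)^{-1}\nabla^2\Phi$ is $n$ times arc length on $-i[\beta,\infty)$. For positive measures, convergence as distributions implies convergence on $C_c(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-2}]
Choose $\Omega\supset\operatorname{supp}\varphi$. By Proposition~\ref{high}.(2) there is $A>R_0$ such that, for small $\ve$, eigenvalues with $|\lambda|\ge(A/2\ve)^2$ produce no frequencies in $\Omega$. We use Lemma~\ref{angular}.(2) with this $A$.

Let $\eta>0$. Proposition~\ref{density}.(1) holds for arbitrary sequences. Arguing by contradiction, we find $\ell_1$ such that for all small $\ve$,
\[
\Bigl|\,\ve\sum_{W_{\ve,m}(\omega,\lambda_{\ell m}(\omega))=0}\varphi(\omega)-\int_{\ve\ell}^\infty\varphi(-it)\,dt\Bigr|\le\eta
\]
whenever $\ell_1\le\ell\le A/\ve$ and $|m|\le\ell$. The finitely many low groups determined by $\ell_1$ contribute $\OO(1/\ve)$ zeros in $\operatorname{supp}\varphi$, by Proposition~\ref{density}.(2). There are $2\ell+1$ values of $m$ for each $\ell$, so
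\[
\ve^3\sum_\omega n_\ve(\omega)\varphi(\omega)
=\ve^2\sum_{\ell_1\le\ell\le A/\ve}(2\ell+1)\int_{\ve\ell}^\infty\varphi(-it)\,dt+\OO(\eta A^2)+o(1).
\]
The Riemann sum converges to
\[
\int_0^\infty2\beta\int_\beta^\infty\varphi(-it)\,dt\,d\beta=\int_0^\infty t^2\varphi(-it)\,dt .
\]
Since $\eta$ is arbitrary, the first assertion follows. The limit measure does not charge the circle $|\omega|=R$, and this gives the second.
\end{proof}

\section{Proofs of the two technical lemmas}

\subsection{Proof of Lemma~\ref{model}}\label{proof-model}
Call a compact path \emph{good} if it avoids $0$, $-\kappa/2$, $-\kappa$ and carries a branch $q$ of $Q_\infty^{1/2}$ with
\[
\re\frac{q\,dz}{z(z+\kappa)}>0 .
\]
For large $j$, a good path is $(c,C/N_j)$-dissipative for \eqref{scaled}, with the branch of $N_jQ_j^{1/2}$ close to $N_jq$. Its length $\tau$ is comparable to $N_j$.

\medskip\noindent
\emph{The case $b=0<\kappa$.} Put $z=\frac\kappa2(\cosh\chi-1)$ and $q=\frac\kappa2\sinh\chi$. Then $q\,dz/(z(z+\kappa))=d\chi$. Let $\chi_Z>0$ correspond to $Z$. The two segments from $\chi=\pm i\pi/3$ to $\chi_Z$ give good paths from $-\kappa/4$ to $Z$ in $\{\re z\ge-\kappa/4\}$. Their branches are opposite at $-\kappa/4$ and principal at $Z$.

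Let $v$ be any nonzero outgoing solution of the $j$-th equation. For large $j$, the origin is the only singular point in a fixed convex set $\{\re z>-\kappa/3,\ |z|<C\}$ containing both paths. There $v$ is a power of $z$ times a holomorphic function, so $v'/v$ is single-valued. The initial values of $\Theta$ on the two paths are therefore reciprocal, and one of them has modulus at most $1$.

Lemma~\ref{sign} on that path gives $\Theta(Z)=\OO(1/N_j)$, uniformly in $v$. In particular, a nonzero solution vanishing at $Z$ is not outgoing. Hence $v_j\not\equiv0$, and we may take $v=v_j$.

\medskip\noindent
\emph{Reduction for $b\notin(-\infty,0]$.} Put $\phi=\arg b$ and fix $\theta\in(|\phi|/2,\pi/2)$. We join $0$ to $Z$ by a path in three pieces, and describe the first and the last piece now.

Let $z_1=X_\kappa(\zeta_1)$, where $|\arg\zeta_1|<\theta$ and $\re\zeta_1$ is large. Then $z_1=X_{\kappa_j}(\zeta_j)$ with $\zeta_j\to\zeta_1$. The first piece is
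\[
z=X_{\kappa_j}(\zeta_j+te^{-i\phi/2}),\qquad t\text{ decreasing from }\infty\text{ to }0 .
\]
By Lemma~\ref{distortion}, $Q_j$ is close to $b^2$ and $Q_j'$ is bounded on it. As in Proposition~\ref{low}, this piece is $(c,C/N_j)$-dissipative for the branch close to $N_jb$. By \eqref{start}, $\Theta\to0$ at its initial end.

The last piece starts at a point $z_2$ with $|z_2|$ large and uses the branch $q=z+\OO(1)$. There $q\,dz/(z(z+\kappa))=(1+\OO(1/z))\,dz/z$. So every logarithmic spiral with $|d\arg z|\le d\log|z|$ is good. For all large $Z$, such a spiral joins $z_2$ to $Z$ with any prescribed number of turns.

It remains to find a good path from such a point $z_1$ to such a point $z_2$ which matches the two branches. We also need that continuation of $v_j'/v_j$ along the three pieces ends with its value on the positive axis. Lemma~\ref{sign} then gives $\Theta(Z)=\OO(1/N_j)$, which is the assertion.

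\medskip\noindent
\emph{The middle piece for $\kappa=0$.} Take the ray $\arg z=\phi/2$, oriented outwards. On it $\arg(b/z)=\phi/2$, so $1+b^2/z^2\notin(-\infty,0]$. The branch $q=z(1+b^2/z^2)^{1/2}$ tends to $b$ at $0$, is asymptotic to $z$ at infinity, and satisfies $\re(q\,dz/z^2)>0$.

Choose the last spiral so that $\arg z$ moves from $\phi/2$ to $0$. On the last two pieces $X_{\kappa_j}^{-1}(z)\to1/z$ uniformly. The whole path is thus the image under $X_{\kappa_j}$ of a path in a fixed set $\mathcal S_{R'}$, $R'>0$, ending on the real axis. For large $j$ the equation is regular on this convex set, by Lemma~\ref{distortion}. So the continuation is the required one.

\medskip\noindent
\emph{The middle piece for $\kappa>0$.} After multiplying $z$ and $b$ by $2/\kappa$, we may assume $\kappa=2$. We construct an arc from $0$ to $\infty$ in $\CC\setminus\{0,-1,-2\}$ with three properties:
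\begin{itemize}
\item its compact subarcs are good;
\item $q\to b$ at $0$ and $q/z\to1$ at $\infty$;
\item it is homotopic to $(0,\infty)$ through arcs from $0$ to $\infty$ in this domain.
\end{itemize}

Such an arc is enough. Any small $z_1$ on it equals $X_2(\zeta_1)$ with $|\im\zeta_1|\le\pi/2$ and $\re\zeta_1$ large. Choose the number of turns of the last spiral according to the homotopy. The last two pieces are then homotopic to a real segment ending at $Z$, with the initial point moving in a small punctured disc about $0$. In that disc $v_j'/v_j$ is single-valued. The homotopy has compact image, so it avoids the singular points of \eqref{scaled} for large $j$.

If $\re b>0$, the positive axis has the three properties. So assume that $b\notin\RR$. The argument below is in the spirit of the theory of complex polynomial vector fields \cite{DES}. Put $Y=z(z+2)$ and $g=q/(z+1)$. Then
\[
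Y=\frac{b^2-g^2}{g^2-1},\qquad
\frac{q\,dz}{z(z+2)}=\frac{g\,dY}{2Y}=\Upsilon:=\frac{(b^2-1)g^2\,dg}{(g^2-b^2)(g^2-1)} .
\]
On the Riemann sphere, $\Upsilon$ has residues $\pm b/2$ at $\pm b$ and $\mp1/2$ at $\pm1$. It has no other poles, and its only zero is $g=0$. Choose $\alpha$ near $\phi/2$ such that
\[
\re e^{i\alpha}>0,\qquad\re(e^{i\alpha}/b)>0,
\]
and such that no nonzero sum of a subset of the residues lies in $ie^{i\alpha}\RR$. Define a vector field $V$ by $\Upsilon(V)=e^{i\alpha}$. Its sources are $b$ and $-1$, and its sinks are $-b$ and $1$. The field $|g|^4(1+|g|^4)^{-1}V$ is smooth on the sphere and has the same orbits, with one further zero at $g=0$.

There is no periodic orbit, and no orbit joins $0$ to itself. Either would form a Jordan curve on which $\int\Upsilon=e^{i\alpha}T$ with $0<T<\infty$. (The time $T$ is finite because $\Upsilon$ has a primitive near $0$.) This contradicts the residue theorem and the choice of $\alpha$.

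By the Poincar\'e--Bendixson theorem \cite[Chapter~1]{PM}, a limit set of a smooth vector field on the sphere with finitely many zeros is a zero, a periodic orbit, or a union of zeros and orbits joining them. A limit set containing a sink or a source consists of that point alone. Hence every nonconstant orbit tends to a zero at each end, and at least one of these two zeros differs from $0$.

Let $\mathcal G_1$ be the set of points whose orbit tends forwards to $1$ or backwards to $-1$. Let $\mathcal G_2$ be the set of points whose orbit tends forwards to $-b$ or backwards to $b$. These nonempty open sets cover the sphere minus $\{0\}$, which is connected. They therefore intersect, and there is an orbit from $b$ to $1$ or from $-1$ to $-b$. The map $g\mapsto-g$ reverses time and exchanges the two types, so an orbit $g(t)$ from $b$ to $1$ exists. Such orbits fill an open set, and we choose one which misses $g=\infty$.

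The points $-g(t)$ lie on an orbit of the other type. Thus $Y(g(t))$ is a simple arc from $0$ to $\infty$ in $\CC\setminus\{0,-1\}$. On a sphere with three punctures, any two simple arcs joining the same two distinct punctures are isotopic \cite[Proposition~2.2]{FM}. So our arc is isotopic to $(0,\infty)$.

Lift this isotopy through the double covering
\[
\CC\setminus\{0,-1,-2\}\ni z\mapsto Y\in\CC\setminus\{0,-1\},
\]
starting from the positive $z$-axis. We obtain an arc $z(t)$ from $0$ to $\infty$ in the required homotopy class. On it, $q=(z+1)g$ is a branch of $Q_\infty^{1/2}$ with the required limits, and $q\,dz/(z(z+2))=e^{i\alpha}dt$. This finishes the proof of Lemma~\ref{model}.

\subsection{Proof of Lemma~\ref{upper}}\label{proof-upper}
By continuity we may assume that $\nu$ is not a negative integer. Put $z=x/\delta$, $\vartheta=z\partial_z$ and $P=(1+z)p(\delta z)$. Equation \eqref{normal} becomes
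\[
\vartheta^2v+\frac{\vartheta P}{P}\,\vartheta v=\delta^{-2}\frac{Q}{P^2}\,v .
\]
By \eqref{coeff}, the functions $\vartheta P/P=\sum_{l\ge1}a_lz^l$ and $Q/P^2=\sum_{l\ge0}b_lz^l$ are holomorphic and uniformly bounded on $|z|\le1/3$. Hence $|a_l|+|b_l|\le C3^l$, and $\delta^{-2}b_0=\nu^2/4$. The coefficients of $v^0=z^{\nu/2}\sum f_nz^n$ satisfy $f_0=1$ and
\[
n(n+\nu)f_n=\sum_{l<n}\bigl(\delta^{-2}b_{n-l}-(l+\nu/2)a_{n-l}\bigr)f_l .
\]
Set $S_n=\sum_{l\le n}3^{-l}|f_l|$. Since $|\nu|\le C/\ve$, we get
\[
S_n\le\Bigl(1+\frac{C(\ve^{-2}+n)}{n|n+\nu|}\Bigr)S_{n-1}.
\]
Take $J=\lceil C_2/\ve\rceil$ with $C_2$ so large that $J\ge2|\nu|$ and the factor in parentheses is at most $2$ for $n>J$. For $n\le J$ the factor is at most $CJ^2/(n|n+\nu|)$. Using $\Gamma(1+\nu)\prod_{n=1}^J(n+\nu)=\Gamma(J+1+\nu)$, we find
\[
\Bigl|\frac{\ve^{-\nu}}{\Gamma(1+\nu)}\Bigr|S_J\le\frac{(CJ^2)^J\,|\ve^{-\nu}|}{J!\,|\Gamma(J+1+\nu)|}\le e^{CJ}.
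\]
The last inequality follows from $\log|\ve^{-\nu}|=\re\nu\log J+\OO(J)$ and Stirling's formula, which gives $\log|\Gamma(J+1+\nu)|=(J+\re\nu)\log J+\OO(J)$.

Thus $|\ve^{-\nu}f_n/\Gamma(1+\nu)|\le6^ne^{C/\ve}$ for all $n$. Summing the series and its derivative at $z=1/12$ proves the lemma at $x=\delta/12$. On $[\delta/12,x_1]$ we have $D\partial_x(\hat v,D\hat v')=(D\hat v',Q\hat v)$, where $Q$ is bounded and $\int dx/D\le C/\ve$. Gronwall's inequality gives the bound at $x_1$.

\appendix
\section{The angular operator and discreteness}
Here we collect the facts about $L_{\ve,m}(\omega)$ used above and prove Theorem~\ref{thm-0}. Since $E'/2=-\Xi y+2\ve^2a^2y(1-y^2)$, we can write
\begin{equation}\label{split}
L_{\ve,m}(\omega)=L^0_{\ve,m}-2a\omega m+V_{\ve,m}(y,\omega),\qquad
L^0_{\ve,m}=-\partial_yE\partial_y+\frac{\Xi^2(m+sy)^2}{E}.
\end{equation}
The function $V_{\ve,m}$ is polynomial in $\omega$ and continuous in $(\ve,y)$, $|y|\le1$. For bounded $\omega$ it is $\OO(1+\ve^2|m|)$. We give $L_{\ve,m}(\omega)$ the domain of the Friedrichs extension of $L^0_{\ve,m}$.

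\begin{lemma}\label{angular}
Let $|\omega|\le R_0$ and let $\ve\ge0$ be small.

\noindent
(1). The resolvent of $L_{\ve,m}(\omega)$ is compact, holomorphic in $\omega$, and converges in norm as $\ve\to0$. Every eigenvalue satisfies
\[
\re\lambda\ge m^2-C(1+|m|),\qquad|\im\lambda|\le C(1+|m|).
\]
(2). Fix $A>0$. If $\ell_1\in s+\ZZ$ is large and then $\ve>0$ is small, the eigenvalues fall into three classes.
\begin{itemize}
\item For $|m|<\ell_1$ there is a \emph{low group} in the disc $|\lambda+2a\omega m|<\ell_1^2$. The boundary of this disc contains no eigenvalue, also for $\ve=0$.
\item For $\ell\in s+\ZZ$ with $\ell_1\le\ell\le A/\ve$ and $|m|\le\ell$, there is one simple eigenvalue $\lambda_{\ell m}(\omega)=\ell(\ell+1)-2a\omega m+\OO(1)$, holomorphic in $\omega$.
\item All other eigenvalues satisfy $|\lambda|\ge(A/2\ve)^2$.
\end{itemize}
\end{lemma}
\begin{proof}
The operator $L^0_{0,m}$ is diagonalized by the spin-weighted spherical harmonics. Its eigenvalues are simple and equal to $\ell(\ell+1)-s^2$, where $\ell\in s+\ZZ$ and $\ell\ge\max(|m|,|s|)$.

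The quadratic form of $L^0_{\ve,m}$ lies between that of $L^0_{0,m}$ and $\Xi^2$ times it. This gives norm resolvent convergence. By the min-max principle, the eigenvalues of $L^0_{\ve,m}$ lie between $\ell(\ell+1)-s^2$ and $\Xi^2(\ell(\ell+1)-s^2)$. Part (1) now follows from \eqref{split} by taking numerical ranges.

For $\ell\le A/\ve+1$ these eigenvalues are $\ell(\ell+1)+\OO(1)$, with gaps $2\ell+\OO(1)$. For $|m|\le A/\ve$ the perturbation $V_{\ve,m}$ is uniformly bounded. On a contour whose distance from the spectrum of $L^0_{\ve,m}$ exceeds $\sup|V_{\ve,m}|$, the resolvent of $L^0_{\ve,m}+tV_{\ve,m}$ exists for $0\le t\le1$. The rank of the Riesz projection is then independent of $t$. This proves (2) for $|m|\le A/\ve$. For larger $|m|$, all eigenvalues are in the third class by (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-0}]
Statement \eqref{nohigh} depends only on Proposition~\ref{high} and includes $\ve=0$. So only finitely many $m$ contribute near a given point of $\CC\setminus\Sigma$. Moreover, the set $\mathcal Z_m$ of frequencies with azimuthal number $m$ is locally the zero set of a single function \eqref{det}. The interior of $\mathcal Z_m$ is therefore open and closed in the connected set $\CC\setminus\Sigma$. It remains to find one point outside $\mathcal Z_m$.

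Fix $m$ and take $\omega=it$ with $t$ large. Then $-ik=t(r^2+a^2)+iam-s(r-M)$. By the numerical range, every eigenvalue satisfies $\re\lambda\ge-a^2t^2-Ct$. Since $0<\Delta\le r^2+a^2$ for $r>r_+$, we obtain
\[
\re\Bigl(-\frac{k^2}\Delta+\lambda+4str\Bigr)\ge(t^2-Ct)r^2>0 .
\]
A solution which is outgoing at both ends decays exponentially at infinity, and $\re\nu_+>0$. Integration by parts in \eqref{radial} thus has no boundary terms and gives
\[
\int_{r_+}^\infty\Bigl(\Delta|u'|^2+\Bigl(-\frac{k^2}\Delta+\lambda+4str\Bigr)|u|^2\Bigr)dr=0 .
\]
Hence $u=0$ and $it\notin\mathcal Z_m$.
\end{proof}

\begin{remark}\label{separation}
For complex $\omega$ the angular operator may have Jordan blocks, but no mode is lost. The operator $L_{\ve,m}(\omega)$ is a bounded perturbation of a self-adjoint operator with trace class resolvent. By Keldysh's theorem \cite[Chapter~V]{GK}, the generalized eigenfunctions of such an operator and of its adjoint are complete. A nonzero outgoing solution of the unseparated equation therefore has a nonzero projection to some generalized eigenspace, for some $m$. Applying a suitable power of $L_{\ve,m}(\omega)-\lambda$ and taking a component gives a nonzero outgoing solution of \eqref{radial}.
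\end{remark}

\end{document}
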